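# Five conjugates suffice: a proof of Vdovin's conjecture on soluble subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every soluble subgroup of a finite group has five conjugates whose intersection lies in the soluble radical. This is best possible and settles both parts of Problem 17.41 of the Kourovka Notebook. We also find the limiting distribution of double coset sizes for maximal soluble subgroups of $S_n$, extending recent results on Sylow subgroups.

## 1. Introduction

A double coset $HxH$ has size $|H|^2$ exactly when $H\cap H^x=1$. Diaconis, Giannelli, Guralnick, Law, Navarro, Sambale and Spink [DGG] and Eberhard [Eb] found the limiting probability of this event for Sylow subgroups of $S_n$. Behind their results lies an older question: how many conjugates of a $p$-subgroup, a nilpotent subgroup or a soluble subgroup must be intersected to get inside the largest normal subgroup of the same kind?

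For $p$-subgroups and nilpotent subgroups the answer is three (Zenkov [Ze]), and two in simple groups (Mazurov–Zenkov [MZ], Burness–Huang [BH]). For soluble subgroups, Problem 17.41(a) of [Kou], attributed to Babai, Goodman and Pyber [BGP], asks whether seven suffice. Vdovin conjectured in Problem 17.41(b) that five suffice. We prove his conjecture.

**Theorem A.** *Let $H$ be a soluble subgroup of a finite group $G$, and let $R(G)$ be the soluble radical. There are $x_1,\dots,x_4\in G$ with*
$$H\cap H^{x_1}\cap H^{x_2}\cap H^{x_3}\cap H^{x_4}\le R(G).$$

Equivalently, a transitive group with soluble point stabilisers and trivial soluble radical has a base of size at most five. The example $S_4\wr S_2<S_8$ shows that five are needed.

Write $b(G,S)$ for the least number of conjugates of $S$ with trivial intersection. Write $\operatorname{reg}(G,S)$ for the number of regular orbits of $G$ on $(G/S)^5$. We prove the strong form of the conjecture.

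**Theorem B.** *Let $T$ be a nonabelian finite simple group, let $S\le\operatorname{Aut}(T)$ be soluble, and let $G=TS$. Then $\operatorname{reg}(G,S)\ge5$.*

### Previous results

Vdovin [Vd] reduced Theorem A to Theorem B. Theorem A was known when $H$ is a maximal subgroup (Burness [Bu3], building on Seress [Se]) or a Hall subgroup (Baykalov–Vdovin–Zenkov [BVZ]).

Theorem B was known for alternating groups [Ba1], sporadic groups [Bu4] and linear groups [Ba2]. Unitary and symplectic groups are treated in Baykalov's thesis [Ba3]. A paper on orthogonal groups was announced in [Ba2], but to my knowledge it has not appeared. For exceptional groups, Burness [Bu2] showed that five conjugates suffice, except possibly inside certain parabolic subgroups of $E_6(q)$ and $E_7(q)$.

Zheng [Zh] recently found the best exponent in the related inequality $|G:R(G)|\le|G:H|^c$. Both parts of Problem 17.41 are still stated as conjectures there.

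### What is new

We settle all the remaining cases, namely the orthogonal groups, $E_6(q)$ and $E_7(q)$. The same argument covers unitary and symplectic groups, so we do not use [Ba3].

The main idea is that $5=2+3$. Two conjugates lying in opposite parabolic subgroups meet inside a Levi subgroup. Each further conjugate can record a vector in a faithful module for that Levi subgroup, and by a theorem of Seress three vectors are enough. The argument is uniform in the field and needs no description of the soluble subgroups. We use the classification of finite simple groups and the results quoted in Section 2, but no new machine computation.

In the last section we return to $S_n$ and extend the theorems of [DGG] and [Eb] to soluble subgroups.

**Theorem C.** *Let each of $H,K\le S_n$ be a maximal soluble subgroup or a Sylow subgroup. Suppose they contain $t_H$ and $t_K$ transpositions, and put $\lambda=t_Ht_K/\binom n2$. For uniformly random $x\in S_n$ and fixed $j\ge0$,*
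$$\Pr\big(|HxK|=2^{-j}|H||K|\big)=e^{-\lambda}\lambda^j/j!+o(1)$$
*as $n\to\infty$, uniformly in $H$ and $K$. For arbitrary soluble $H,K\le S_n$ we have $\Pr(H\cap K^x=1)\ge e^{-9/2}-o(1)$, and this constant is sharp.*

## 2. Quoted results and reductions

**(Q1)** (Seress [Se].) A soluble group acting faithfully and irreducibly on a finite $\mathbb F_p$-space $E$ has a regular orbit on $E^3$. Also, for every finite soluble permutation group there is a colouring of the points with at most five colours that is preserved only by the identity.

**(Q2)** Theorem B holds if $T$ is alternating [Ba1], sporadic [Bu4], or $\mathrm{PSL}_n(q)$ [Ba2, Theorem 1.1].

In (Q3) and (Q4), $G$ is almost simple with socle $T$ not isomorphic to a group in (Q2), and $M$ is a core-free maximal subgroup. We call $M$ *parabolic* if it is the normaliser of a proper parabolic subgroup of $T$.

**(Q3)** (Burness [Bu3, Theorem 2].) If $M$ is soluble, then $b(G,M)\le4$, unless $T=\mathrm{PSU}_5(2)$ and $M$ is parabolic.

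**(Q4)** ([Bu1, Theorem 1.1], [BLS], [Bu2, Theorem 1].) We have $b(G,M)\le5$ unless $T=E_7(q)$ and $M=P_7$, or $T=E_6(q)$ and $M\in\{P_1,P_6\}$, or the action on $G/M$ is standard.

For a standard action, $T$ can be identified with a classical group whose natural $n$-dimensional module $V$ is unitary ($n\ge3$), symplectic ($n\ge4$) or orthogonal ($n\ge5$, with $q$ odd if $n$ is odd). This can be done so that either $M$ is parabolic, or $G$ is induced by semisimilarities of $V$ and $M$ is the stabiliser of one of the following:

- **(a)** a pair $\{A,A^\perp\}$, with $A$ a proper nonzero nondegenerate subspace;
- **(b)** a pair of complementary totally singular subspaces;
- **(c)** a nonsingular $1$-space, with $V$ orthogonal and $q$ even;
- **(d)** a quadratic form polarising to the given form, with $V$ symplectic and $q$ even.

This list includes all the subspace subgroups of [Bu1]; see [KL] and [BHR] for the maximal subgroups. If $G$ involves triality or the exceptional graph automorphism of $\mathrm{Sp}_4(q)$, the only subspace subgroups are parabolic.

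**(Q5)** (Liebeck–Saxl [LS, Theorem 1].) In a faithful transitive action of an almost simple group with socle $\mathrm P\Omega_{10}^+(q)$, each $x\ne1$ fixes a proportion at most $4/(3q)$ of the points. (The transitive case follows from the primitive case by considering the orbits of the group generated by $x$ and the socle.)

**Lemma 2.1.** *Let $G$ be almost simple, and let $S\le M$ be core-free subgroups.*

1. *We have $\operatorname{reg}(G,S)\ge\operatorname{reg}(G,M)$.*
2. *If $b(G,S)\le4$, then $\operatorname{reg}(G,S)\ge5$.*
3. *If $S\ne M$ and $S$ has a regular orbit on $(G/M)^4$, then $\operatorname{reg}(G,S)\ge16$. Such an orbit exists if $b(G,M)\le5$.*

*Proof.* For (1), take preimages of regular orbits. For (2), the $|G:S|\ge5$ extensions of a regular $4$-tuple lie in distinct regular orbits. For (3), note that $\operatorname{reg}(G,S)$ is the number of regular $S$-orbits on $(G/S)^4$. The preimage of the given orbit consists of $|M:S|^4$ of these. ∎

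For completeness we include Vdovin's reduction.

**Theorem B implies Theorem A.** We may assume $R(G)=1$. The socle of $G$ is then a product of nonabelian simple groups and has trivial centraliser. We will conjugate by elements of the socle, so each $H$-orbit of simple factors can be treated separately. Thus it suffices to consider a soluble group $H\le\operatorname{Aut}(T^k)$ inducing a transitive group $\Pi\le S_k$ on the factors, and to find five $T^k$-conjugates of $H$ with trivial intersection.

Let $S\le \operatorname{Aut}(T)$ be the soluble group induced on the first factor by its normaliser in $H$. Identifying the factors by elements of $H$ gives $H\le S\wr\Pi$. Put $\Omega=TS/S$. The group $TS\wr\Pi$ acts on $\Omega^k$ with point stabiliser $S\wr\Pi$, and $T^k$ is transitive.

Five points of $\Omega^k$ amount to $k$ elements of $\Omega^5$. Take a colouring $c:\{1,\dots,k\}\to\{1,\dots,5\}$ for $\Pi$ as in (Q1), and choose the $j$th element in the $c(j)$th regular $TS$-orbit. An element fixing all five points preserves $c$. It therefore lies in $(TS)^k$, and so is trivial. ∎

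## 3. Three vectors

The next lemma is a variant of (Q1). For $O_p(X)=1$, the existence of one regular orbit is known even for $p$-soluble groups [HM]. We allow $|O_p(X)|=p$ in order to handle graph automorphisms.

**Lemma 3.1.** *Let a soluble group $X$ act faithfully on a nonzero finite $\mathbb F_p$-space $W$. If $|O_p(X)|\le p$, then $X$ has at least five regular orbits on $W^3$.*

*Proof.* Put $Y=O_p(X)$. Let $J$ be the radical of the module $W$, and let $K\ge Y$ be the kernel of $X$ on $W/J$. If $N\le K$ is a normal $p'$-subgroup of $X$, then $W=C_W(N)+J$. Hence $C_W(N)=W$ and $N=1$. So the Fitting subgroup of $K$ is $Y$, and $C_K(Y)=Y$. It follows that $|K|\le p(p-1)$ and that the elements of $K\setminus Y$ have order prime to $p$.

Write $W/J=E_1\oplus\dots\oplus E_t$ with each $E_i$ irreducible. If $Y\ne1$, then $C_W(Y)$ is a proper submodule, so we may arrange that it projects to zero in $E_1$. By (Q1), choose in each $E_i^3$ a nonzero triple whose stabiliser acts trivially on $E_i$. The sum of these triples has stabiliser $K$.

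Its lifts to $W^3$ form a coset of $J^3$. No lift is fixed by a nontrivial element of $Y$. An element of $K\setminus Y$ has order prime to $p$ and is trivial on $W/J$, so it is nontrivial on $J$. It therefore fixes a proportion at most $p^{-3}$ of the lifts. Since $|K|<p^3$, some lift is regular.

The perfect group $\Sigma=\mathrm{SL}_3(p)$ acts on $W^3=W\otimes\mathbb F_p^3$ and commutes with $X$. Suppose there are at most four regular $X$-orbits. Then $\Sigma$ preserves each of them, since $S_4$ is soluble. It acts on each through the centraliser of the regular representation of $X$, which is soluble, so it acts trivially. But $\Sigma$ fixes only the zero triple. Hence the zero triple is regular and $X=1$. Then there are $|W|^3\ge8$ regular orbits, a contradiction. ∎

From here to the end of Section 5 we assume the following.

> **(∗)** $T$ is a simple unitary, symplectic or orthogonal group, or $E_7(q)$, where $q=p^\nu$. It is not isomorphic to a group in (Q2), and $T\le G\le\operatorname{Aut}(T)$. If $T=\mathrm{Sp}_4(q)$ with $q$ even, then $G$ is induced by semisimilarities.

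Let $P_0,P_0^-$ be opposite proper parabolic subgroups of $T$, with unipotent radicals $Q,Q^-$. Put
$$P=N_G(P_0),\qquad P^-=N_G(P_0^-),\qquad L=P\cap P^-.$$
The group $Q$ acts regularly on the parabolic subgroups opposite to $P_0$. Hence $P=Q\rtimes L$, and by symmetry $P\cap Q^-=1$.

**Lemma 3.2.** *Let $X\le L$ be soluble with $O_p(X\cap T)=1$. Then $X$, acting by conjugation, has at least five regular orbits on $Q^3$, and likewise on $(Q^-)^3$.*

*Proof.* Write $T=O^{p'}(\mathbf G^F)$, where $\mathbf G$ is an adjoint simple algebraic group and $F$ is the Frobenius map of a standard, possibly twisted, $\mathbb F_q$-structure. Let $\varphi$ be the standard $p$-power map.

By Steinberg's theorem [GLS, §2.5], each element of $G$ is induced by a map $g\delta\varphi^i$. Here $g\in\mathbf G^F$, $\delta$ is a graph automorphism of the algebraic group commuting with $F$, and $0\le i<\nu$. The elements with $i=0$ form a normal subgroup $G_1$. The index $|\mathbf G^F:T|$ is prime to $p$, and the group of graph automorphisms has order dividing $6$. Hence
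$$|G_1:T|_p\le p.\tag{1}$$

We may assume that $P_0,P_0^-$ come from standard opposite parabolic subgroups $\mathbf{QL}$ and $\mathbf Q^-\mathbf L$. For elements of $L$ we then have $g\in\mathbf L$, and $\delta$ normalises $\mathbf L$ and $\mathbf Q$.

The *level* of a root is the sum of its coefficients at the simple roots outside $\mathbf L$. Let $\mathbf Q_2$ be generated by the root subgroups of level at least two. Then $\mathbf W=\mathbf Q/\mathbf Q_2$ is a vector space on which $\mathbf L$ acts linearly, with weights the roots of level one (compare [ABS]). The space $W=\mathbf W^F$ is an $\mathbb F_q$-form of $\mathbf W$, and $Q\to W$ is onto by Lang's theorem. The group $L$ acts semilinearly on $W$, and the elements acting linearly are those of $L\cap G_1$.

*We claim that $L$ is faithful on $W$.* First, the roots of level one generate the root lattice. Indeed, a simple root outside $\mathbf L$ has level one. For a simple root $\alpha$ of $\mathbf L$, take a shortest path in the Dynkin diagram from $\alpha$ to a node outside $\mathbf L$. If $\beta$ is the sum of the simple roots on this path, then $\beta$ and $\beta-\alpha$ are roots of level one.

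Since $\mathbf G$ is adjoint, a maximal torus of $\mathbf L$ is therefore faithful on $\mathbf W$. So the kernel of $\mathbf L$ on $\mathbf W$ is a normal unipotent subgroup of a connected reductive group, and is trivial.

Now let $x\in L$ act trivially on $W$. Then $x\in G_1$ and $x$ is trivial on $\mathbf W$. As $\mathbf L$ is faithful on $\mathbf W$, the element $x$ centralises $\mathbf L$. An automorphism of $\mathbf G$ centralising a maximal torus is induced by an element of that torus. Hence $x\in\mathbf L$, and $x=1$. This proves the claim.

Let $Z=\mathbb F_q^\times$ act on $W$ by scalars, and consider the soluble group $XZ\le\Gamma\mathrm L(W)$. Its subgroup $O_p(XZ)$ centralises the normal $p'$-subgroup $Z$, so it is linear and lies in $(X\cap G_1)Z$. In this group $X\cap G_1$ is normal of index prime to $p$. Hence $O_p(XZ)\le X\cap G_1$. It meets $T$ trivially, so $|O_p(XZ)|\le p$ by (1).

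By Lemma 3.1, $XZ$ has at least five regular orbits on $W^3$. So does $X$, and we take preimages in $Q^3$. The statement for $Q^-$ follows by symmetry. ∎

## 4. Soluble subgroups of parabolic subgroups

We keep the notation of Lemma 3.2.

**Lemma 4.1.** *Let $S\le P$, and suppose that $P_0^-=P_0^g$ for some $g\in T$. Let $X\le L$ be soluble with $O_p(X\cap T)=1$. Suppose there are $h_1,h_2,h_3\in P$ with*
$$L\cap S\cap S^{h_1}\cap S^{h_2}\cap S^{h_3}\le X.$$
*Then $\operatorname{reg}(G,S)\ge5$.*

*Proof.* For $u=(u_1,u_2,u_3)\in(Q^-)^3$, put
$$\omega(u)=(S,\ Sg,\ Sh_1u_1,\ Sh_2u_2,\ Sh_3u_3).$$
Suppose that $\omega(u)y=\omega(u')$ with $y\in G$. The first two coordinates give $y\in S\cap S^g\le L$. The others give $Sh_iy\,u_i^y=Sh_iu_i'$. Thus $Pu_i^y=Pu_i'$, and $P\cap Q^-=1$ gives $u_i^y=u_i'$. Cancelling, we get $y\in S^{h_i}$.

So $y\in X$ and $u^y=u'$. Representatives of distinct regular $X$-orbits on $(Q^-)^3$ therefore give distinct regular $G$-orbits. Now apply Lemma 3.2. ∎

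For classical groups we use the following notation. The natural module $V$ is defined over $\mathbb F=\mathbb F_q$, or $\mathbb F_{q^2}$ in the unitary case, and $\zeta$ generates $\mathbb F^\times$. The form $(\ ,\ )$ is linear in its first argument. In the orthogonal case it is the polarisation of a quadratic form $\kappa$. In the other cases "singular" means isotropic.

A semisimilarity $x$ has a field automorphism $\sigma$ and a multiplier $\tau$. They satisfy $(xu,xv)=\tau(u,v)^\sigma$, and $\kappa(xv)=\tau\kappa(v)^\sigma$ in the orthogonal case. If $S$ is induced by semisimilarities, $\hat S$ denotes its full preimage in the semisimilarity group. To *rescale* $x\in\hat S$ is to multiply it by a scalar.

**Proposition 4.2.** *Assume (∗). Let $S$ be a maximal soluble subgroup of $G$, with $G=TS$ and $O_p(S\cap T)\ne1$. Then $\operatorname{reg}(G,S)\ge5$.*

*Proof.* Put $Q=O_p(S\cap T)$. By maximality of $S$, every $S$-invariant $p$-subgroup of $T$ lies in $Q$. In particular $Q=O_p(N_T(Q))$. By the Borel–Tits theorem [GLS, §3.1], $P_0=N_T(Q)$ is a parabolic subgroup with unipotent radical $Q$.

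For any choice of opposite parabolic subgroup, $Q\le S\le P=Q\rtimes L$. Hence
$$X=S\cap L\quad\text{satisfies}\quad O_p(X\cap T)\cong O_p\big((S\cap T)/Q\big)=1.\tag{2}$$
If $P_0$ is $T$-conjugate to its opposite, apply Lemma 4.1 with all $h_i=1$.

Under (∗), only one case remains. Here $T=\mathrm P\Omega_{2m}^+(q)$ with $m\ge5$ odd, and $P_0$ is the stabiliser of a totally singular flag
$$0=U_0<U_1<\dots<U_k=U,\qquad \dim U=m,\qquad c:=\dim U_{k-1}\le m-2.$$
The group $S$ stabilises each $U_i$. Recall that two maximal totally singular subspaces lie in the same $T$-orbit if and only if their intersection has even codimension in each.

Given a hyperbolic basis $e_1,\dots,e_m,f_1,\dots,f_m$ with $U_i=\langle e_j:j\le\dim U_i\rangle$, put
$$U_i'=\langle f_j:j\le\dim U_i\rangle,\qquad B=\langle f_j:j>c\rangle.$$
For $i=1,2,3$ define
$$B_i=\begin{cases}B&\text{if $m-c$ is even},\\ \langle e_{c+i}\rangle\oplus\langle f_j:j>c,\ j\ne c+i\rangle&\text{if $m-c$ is odd}.\end{cases}$$
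In both cases $U_{k-1}\oplus B_i$ lies in the $T$-orbit of $U$, and
$$B=(B_1\cap B_2)+(B_1\cap B_3)+(B_2\cap B_3).\tag{3}$$

**Case $k\ge2$.** Take $L$ to be the stabiliser of all the $U_i$ and $U_i'$, and take $X$ as in (2). Let $P'$ be the stabiliser in $G$ of $U_1,\dots,U_{k-1}$. The parabolic subgroup $P'\cap T$ is $T$-conjugate to its opposite, the stabiliser of $U_1',\dots,U_{k-1}'$. Let $L'\ge L$ be the stabiliser in $G$ of both shorter flags.

Choose $h_i\in P'$ taking $U$ to $U_{k-1}\oplus B_i$. An element of $L'\cap S\cap S^{h_1}\cap S^{h_2}\cap S^{h_3}$ stabilises each subspace
$$(U_{k-1}\oplus B_i)\cap(U_{k-1}+U_{k-1}')^\perp=B_i.$$
By (3) it stabilises $U_k'=U_{k-1}'\oplus B$, so it lies in $X$. Now apply Lemma 4.1 to $P'$ and $L'$.

**Case $k=1$.** Here $S$ is irreducible on $U$. Otherwise it would normalise a smaller parabolic subgroup, with larger unipotent radical. Let $Y$ be the group induced by $\hat S$ on $U$. It contains the scalars, so it is irreducible over $\mathbb F_p$. By (Q1), some three vectors have trivial joint stabiliser in $Y$.

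We may take these vectors to be linearly independent over $\mathbb F_q$. Indeed, suppose they lie in a plane $\langle e_1,e_2\rangle$. The stabiliser $C\le Y$ of $e_1$ and $e_2$ contains no nontrivial linear map. Take a $1$-space $\ell\le U$ outside the plane. By Hilbert's Theorem 90, the stabiliser $C_\ell$ fixes a nonzero $w\in\ell$. Then $e_3=\zeta w$ has trivial stabiliser in $C$.

Choose the hyperbolic basis so that $e_1,e_2,e_3$ have trivial joint stabiliser in $Y$. Define a linear map $\psi:U\to B$ by
$$\psi e_1=f_2+f_3,\qquad \psi e_2=-f_1+f_3,\qquad \psi e_3=-f_1-f_2,\qquad \psi e_j=0\quad(j>3).$$
Its graph $B_4=\{u+\psi u:u\in U\}$ is totally singular and meets $U$ in codimension two. So $B_1,\dots,B_4$ all lie in the $T$-orbit of $U$, which we identify with $G/P$.

Suppose $x\in\hat S$ stabilises $B_1,\dots,B_4$. By (3) it stabilises $B$, so it commutes with $\psi$. For $i\le3$ it stabilises $U\cap B_i=\langle e_i\rangle$, say $xe_i=\lambda_ie_i$. Since $(\psi e_i,e_j)=1$ for $1\le i<j\le3$, we get
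$$\lambda_1\lambda_2=\lambda_1\lambda_3=\lambda_2\lambda_3=\tau.$$
The $\lambda_i$ are therefore equal, and after rescaling $\lambda_i=\tau=1$. So $x$ is trivial on $U$. It is then a linear isometry stabilising $B$, and hence $x=1$.

Thus $S$ has a regular orbit on $(G/P)^4$. As $P$ is insoluble, Lemma 2.1(3) applies. ∎

## 5. The other subspace stabilisers

We now record three vectors of the natural module using four points of $G/M$.

**Lemma 5.1.** *Let $B$ be a nondegenerate unitary, symplectic or quadratic space containing a nonzero singular vector. Let $D\le B$ with $\dim D\le3$. There are nonzero singular vectors $b_1,\dots,b_4\in B$ such that:*

- *their span contains $D$ and has dimension $\min(4,\dim B)$;*
- *$(b_1,b_2)=1$ and $(b_3,b_2)=\zeta$;*
- *$\langle b_4\rangle=\langle b_1\rangle$ if $\dim B\le3$.*

*Proof.* If $\dim B\le4$, put $B_0=B$ and let $b_1$ be any nonzero singular vector. Otherwise enlarge $D$ to dimension three. It then contains a nonzero singular vector $b_1$, and we choose a $4$-space $B_0\ge D$ not contained in $b_1^\perp$.

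In either case $B_0$ contains a singular vector $b_2$ with $(b_1,b_2)=1$. Write $B_0=\langle b_1,b_2\rangle\perp\langle w_3,w_4\rangle$, with $w_4=0$ if $\dim B\le3$. For $i=3,4$, put $b_i=\zeta(b_1+c_ib_2+w_i)$. Here $c_i$ is chosen to make $b_i$ singular, with $c_i=0$ if $w_i=0$. ∎

Note that **a semisimilarity fixing $b_1,b_2,b_3$ has $\tau=1$ and $\sigma=1$**.

**Proposition 5.2.** *Assume (∗), with $G$ induced by semisimilarities of $V$. Let $M$ be as in (a)–(d) of (Q4). If $S\le M$ is soluble and $O_p(S\cap T)=1$, then $S$ has a regular orbit on $(G/M)^4$.*

*Proof.* The group $O_p(\hat S)$ centralises the scalars, so it consists of linear similarities. It meets the quasisimple group $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$ or $\Omega(V)$ trivially. The index of that group in the similarity group has $p$-part at most $p$, so $|O_p(\hat S)|\le p$.

By Lemma 3.1, there is a subspace $D\le V$ of dimension at most three that is fixed pointwise by no nontrivial element of $\hat S$. In cases (a), (c) and (d), we find four points of $G/M$ such that any $x\in\hat S$ fixing them can be rescaled to fix $D$ pointwise.

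**(a)** Put $B=A^\perp$, and assume $\dim A\le\dim B$. The bounds on $n$ ensure that $B$ contains a nonzero singular vector. Apply Lemma 5.1 to the projection of $D$ to $B$, obtaining $b_1,\dots,b_4$.

Let $d=\min(3,\dim A)$. Choose independent vectors $a_1,\dots,a_d\in A$ whose span contains the projection of $D$ to $A$. Put $a_i=a_1+\dots+a_d$ for $d<i\le4$. Let $A_i$ be the graph of
$$\phi_i:A\to B,\qquad v\mapsto(v,a_i)b_i.$$
The unipotent radical of the stabiliser of $\langle b_i\rangle$ contains an Eichler transformation acting on $b_i^\perp$ as $v\mapsto v+(v,a_i)b_i$. It takes $A$ to $A_i$, so the pairs $\{A_i,A_i^\perp\}$ are points of $G/M$. We have
$$A\cap A_i=A\cap a_i^\perp,\qquad B\cap A_i^\perp=B\cap b_i^\perp,\qquad A\cap A_i^\perp=B\cap A_i=0.\tag{4}$$

Let $x\in\hat S$ fix the four pairs. Suppose first that $x$ interchanges $A$ and $B$, so that $\dim A=\dim B\ge2$. By (4), $x$ takes $A_i$ to $A_i^\perp$, and hence takes $\langle a_i\rangle$ to $\langle b_i\rangle$, for every $i$. If $\dim B\ge4$, this is impossible because the $b_i$ are independent and the $a_i$ are not. If $\dim B\le3$, it is impossible because $\langle b_4\rangle=\langle b_1\rangle$ and $\langle a_4\rangle\ne\langle a_1\rangle$.

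So $x$ stabilises $A$ and $B$. By dimension or by (4), it stabilises each $A_i$, and so commutes with $\phi_i$. This gives
$$xa_i=\lambda_ia_i,\qquad xb_i=\mu_ib_i,\qquad \lambda_i\bar\mu_i=\tau,$$
where the bar is the field involution in the unitary case and is trivial otherwise. The relations $a_i=a_1+\dots+a_d$ for $i>d$ force all the $\lambda_i$ to be equal. So all the $\mu_i$ are equal, and we rescale $x$ so that $\mu_i=1$. Then $\tau=1$ and $\sigma=1$, and hence $\lambda_i=1$. Thus $x$ is linear and fixes all the $a_i$ and $b_i$, so it fixes $D$ pointwise.

**(b)** Let the pair be $\{U,U'\}$. The stabilisers $T_U$ and $T_{U'}$ are opposite parabolic subgroups. Let $Q$ be the unipotent radical of $T_U$, and let $X\trianglelefteq S$ be the subgroup stabilising both subspaces. Then $O_p(X\cap T)=1$. By Lemma 3.2, there is a triple $(u_1,u_2,u_3)\ne(1,1,1)$ in $Q^3$ with trivial centraliser in $X$.

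Suppose $x\in S$ fixes the three pairs $\{U,u_iU'\}$. If $u_i\ne1$, then $U$ is the only common member of $\{U,U'\}$ and $\{U,u_iU'\}$. Hence $x\in X$, and $x$ stabilises every $u_iU'$. Since $Q$ acts regularly on the totally singular complements of $U$, the element $x$ centralises every $u_i$. So $x=1$.

**(c)** Let $M$ stabilise $\langle a_0\rangle$, with $\kappa(a_0)=1$. The group $T$ is transitive on nonsingular $1$-spaces. Let $D_0$ be a $4$-space containing $D$ and $a_0$. We construct $a_1,\dots,a_4$ with $\kappa(a_i)=1$ and $D_0\le\langle a_0,\dots,a_4\rangle$, and with $(a_0,a_4)=\zeta$ if $q>2$.

Suppose $q\ge4$. For each nonzero linear form $\ell$ on $D_0$, the product $\ell\kappa$ is a nonzero polynomial of degree $3<q$, so it is a nonzero function. Hence the nonsingular vectors of $D_0$ span it. Extend $a_0$ to a basis $a_0,\dots,a_3$ of $D_0$ with $\kappa(a_i)=1$. Next choose $v$ with $(a_0,v)=\zeta$. The nondegenerate space $\langle a_0,v\rangle^\perp$ contains a vector $w$ with $\kappa(w)=1+\kappa(v)$. Put $a_4=v+w$.

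Suppose $q=2$. If the nonsingular vectors of $D_0$ span it, choose a basis as before and put $a_4=a_3$. A nonzero polynomial function of degree at most two on $\mathbb F_2^4$ is nonzero at four or more points. So in the remaining case the nonsingular vectors span a hyperplane of $D_0$, with a nonsingular basis $a_0,a_1,a_2$. Take $w\in D_0$ outside this hyperplane; it is singular. Choose a nonsingular vector $a_3\in w^\perp$ in $V$, and put $a_4=a_3+w$.

Now let $x\in\hat S$ stabilise every $\langle a_i\rangle$. Since $q$ is even, we can rescale so that $\tau=1$. Then $\kappa(a_i)=1$ forces $xa_i=a_i$. If $q>2$, then $(a_0,a_4)=\zeta$ gives $\sigma=1$. So $x$ is linear and fixes $D$ pointwise.

**(d)** Rescale all semisimilarities so that $\tau=1$, and let $M$ stabilise the quadratic form $\kappa$. Apply Lemma 5.1 to $D$ in the quadratic space $(V,\kappa)$. The form
$$\kappa_i(v)=\kappa\big(v+(v,b_i)b_i\big)=\kappa(v)+(v,b_i)^2$$
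is the image of $\kappa$ under a symplectic transvection, so it is a point of $G/M$. If $x\in\hat S$ fixes $\kappa_i$, then $(xv,b_i)=(v,b_i)^\sigma=(xv,xb_i)$ for all $v$, so $xb_i=b_i$. If this holds for all $i$, then $x$ is linear and fixes $D$ pointwise. ∎

## 6. The groups $E_6(q)$

The parabolic subgroups $P_1$ and $P_6$ are not conjugate to their opposites, so we argue differently.

**Proposition 6.1.** *Let $T=E_6(q)$ and $G=TS$, where $S$ is soluble and normalises a parabolic subgroup of type $P_1$ or $P_6$. Then $\operatorname{reg}(G,S)\ge5$.*

*Proof.* After applying a graph automorphism we may assume the type is $P_1$. Let $P\ge S$ be the normaliser in $G$ of this parabolic subgroup.

We use the standard $27$-dimensional module (see [As] and [Wi, §4.10]). Let $\mathbb O$ be the split octonion algebra over $\mathbb F_q$, with norm $N$ and trace $\operatorname{tr}$. Let
$$J=\langle E_1,E_2,E_3\rangle\oplus\mathbb O_1\oplus\mathbb O_2\oplus\mathbb O_3,$$
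where each $\mathbb O_i$ is a copy of $\mathbb O$. It carries the cubic polynomial
$$\Delta(\alpha_1,\alpha_2,\alpha_3\mid x_1,x_2,x_3)=\alpha_1\alpha_2\alpha_3-\sum_i\alpha_iN(x_i)+\operatorname{tr}(x_1x_2x_3).$$
The group $G$ is a group of semisimilarities of $\Delta$ modulo scalars. The set $G/P$ is the set of rank one points, that is, points where all partial derivatives of $\Delta$ vanish.

The rank one points with $\alpha_1\ne0$ are spanned by the vectors
$$w(y,z)=(1,N(z),N(y)\mid\overline{yz},y,z),\qquad y,z\in\mathbb O.$$
They are permuted regularly by the unipotent radical $Q^-$ of the stabiliser in $T$ of the hyperplane $\alpha_1=0$.

For a rank one point $\omega$, the derivative of $\Delta$ along $\omega$ is a quadratic form. Its polarisation has a radical $R_\omega$ of codimension ten. The projective action of $G_\omega$ on $J/R_\omega$ gives a homomorphism $\pi_\omega$ onto an almost simple group with socle $\mathrm P\Omega_{10}^+(q)$. For $\omega=\langle E_1\rangle$, the form is $\alpha_2\alpha_3-N(x_1)$ and $R_\omega=\langle E_1\rangle\oplus\mathbb O_2\oplus\mathbb O_3$.

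Write $\mathbb O=\mathbb H\perp\mathbb H\ell$, where $\mathbb H=M_2(\mathbb F_q)$ and $N(\ell)\neq 0$. If $\zeta$ generates $\mathbb F_q^\times$, the matrices $a=\zeta e_{12}$ and $b=e_{21}$ generate $\mathbb H$ as a ring. Let $K$ be the stabiliser in $G$ of the five points
$$\omega_i=\langle E_i\rangle\quad(i=1,2,3),\qquad \omega_4=\langle w(1,1)\rangle,\qquad \omega_5=\langle w(a,b)\rangle.$$

**Step 1: $|K|\le q^3-q$.** We begin with the classical computation of the stabiliser of a quadrangle (compare [SV]). Represent an element of $K$ by a $\sigma$-semilinear map $g$ fixing $w(1,1)=(1,1,1\mid1,1,1)$.

The map $g$ preserves $R_{\omega_2}\cap R_{\omega_3}=\mathbb O_1$, and similarly $\mathbb O_2$ and $\mathbb O_3$. So it fixes each $E_i$ and induces maps $g_i$ on $\mathbb O_i$ with $g_i(1)=1$. Its multiplier is $1$, because $\Delta(E_1+E_2+E_3)=1$. Hence
$$N(g_ix)=N(x)^\sigma,\qquad \operatorname{tr}\big((g_1x)(g_2y)(g_3z)\big)=\operatorname{tr}(xyz)^\sigma.$$
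The nondegenerate bilinear form $\operatorname{tr}(uz)$ is determined by $N$ and the element $1$. So $\operatorname{tr}((g_3u)(g_3z))=\operatorname{tr}(uz)^\sigma$. Taking $u=xy$ gives $(g_1x)(g_2y)=g_3(xy)$. Setting $x=1$ and $y=1$ in turn shows that $g_1=g_2=g_3$ is a ring automorphism $\theta$ of $\mathbb O$.

Since $g$ stabilises $\omega_5$, the map $\theta$ fixes $a$ and $b$. So it fixes $\mathbb H$ pointwise and is linear. It preserves $\mathbb H^\perp$, so $\theta(\ell)=c\ell$ with $c\in\mathbb H$ and $N(c)=1$. The element $c\in\mathrm{SL}_2(q)$ determines $g$.

**Step 2: each $\pi_{\omega_i}$ is injective on $K$.** For $i\le3$, the map $g$ acts on $J/R_{\omega_i}\cong\mathbb F_q^2\oplus\mathbb O$ as $1\oplus\theta$. This is a scalar only if $g=1$.

For $i=4,5$, there is a unique $u\in Q^-$ taking $\omega_1$ to $\omega_i$. The group $K$ normalises $Q^-$ and fixes both points, so it centralises $u$. Thus $K\cap\ker\pi_{\omega_i}=(K\cap\ker\pi_{\omega_1})^u=1$.

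**Step 3: counting.** Let $F_i$ be the fibre of $G/S\to G/P$ over $\omega_i$. It is a transitive $G_{\omega_i}$-set with soluble stabilisers, and their images under $\pi_{\omega_i}$ are core-free. By Step 2 and (Q5), each nontrivial element of $K$ fixes a proportion at most $4/(3q)$ of $F_i$.

The proportion of tuples in $F_1\times\dots\times F_5$ with nontrivial stabiliser is therefore at most
$$(q^3-q-1)\Big(\frac4{3q}\Big)^5<\frac23.$$
Indeed, the left side is $160/243$ for $q=2$, and is less than $1024/(243q^2)<1/2$ for $q\ge3$.

Two of these tuples lie in the same $G$-orbit only if they lie in the same $K$-orbit. Also $|F_i|>q^2$, by the minimal degree of $\mathrm P\Omega_{10}^+(q)$ [KL, Table 5.2.A]. Hence $\operatorname{reg}(G,S)\ge q^{10}/(3q^3)>5$. ∎

## 7. Proof of Theorem B

By (Q2) and the classification, we may assume that $T$ is of Lie type and is not isomorphic to a group in (Q2). By Lemma 2.1(1), we may assume that $S$ is a maximal soluble subgroup of $G$. Let $M\ge S$ be a maximal subgroup of $G$. It is core-free because $G=TS$.

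If $S=M$, then (Q3) and Lemma 2.1(2) give the result, unless $T=\mathrm{PSU}_5(2)$ and $S$ is parabolic. That case is covered by Proposition 4.2.

So assume $S<M$. Then $M$ is insoluble. If $b(G,M)\le5$, apply Lemma 2.1(3). Otherwise $(G,M)$ is one of the exceptions in (Q4). If $T=E_6(q)$, apply Proposition 6.1.

We are left with $T=E_7(q)$ and $M=P_7$, and with the standard actions. For the latter, identify $T$ with a classical group as in (Q4). Hypothesis (∗) holds. Indeed, if $G$ involved the exceptional graph automorphism of $\mathrm{Sp}_4(q)$, then $M$ would be the normaliser of a Borel subgroup, which is soluble.

If $O_p(S\cap T)\ne1$, apply Proposition 4.2. If $O_p(S\cap T)=1$, then by maximality $S$ normalises no nontrivial $p$-subgroup of $T$. So $M$ is not parabolic, and it is of one of the types (a)–(d). Apply Proposition 5.2 and Lemma 2.1(3).

This proves Theorem B, and with it Theorem A. ∎

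## 8. Proof of Theorem C

As in Eberhard [Eb], we count elements by the size of their support.

Call $H\le S_n$ a *tower* if it is the direct product, over its orbits, of iterated wreath products of soluble primitive groups. Every soluble subgroup lies in a tower. So maximal soluble subgroups are towers, and so are Sylow subgroups. We prove the limit law for all towers $H,K$.

Let $s(h)$ be the number of points moved by $h$, and put $f_H(y)=\sum_{h\in H}y^{s(h)}$. We claim that
$$f_H(y)\le(1+81y^2)^{n-1}\qquad(0\le y\le1/9).\tag{5}$$
We use Dixon's bound [Di], which implies that a soluble permutation group of degree $m$ has order at most $3^{m-1}$.

A soluble primitive group $R$ of degree $k\ge2$ is affine, so its nontrivial elements move at least $\max(2,k/2)$ points. Hence
$$f_R(y)\le1+3^ky^{\max(2,k/2)}\le1+81y^2.$$
If $H=H_1\wr R$, with $H_1$ of degree $m$, then $|H_1|y^m\le y$. Therefore
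$$f_H(y)=\sum_{\rho\in R}f_{H_1}(y)^{k-s(\rho)}\big(|H_1|y^m\big)^{s(\rho)}\le f_{H_1}(y)^kf_R(y).$$
Since $f$ is multiplicative over direct products, (5) follows by induction.

Taking $y=\frac19\sqrt{s/n}$ shows that at most $(9e)^s(n/s)^{s/2}$ elements of $H$ move exactly $s$ points. A fixed-point-free permutation of $s$ points has centraliser of order at most $s^{s/2}$. So a conjugacy class $C$ of $S_n$ whose elements move $s$ points has $|C|\ge(n/e)^ss^{-s/2}$. Summing over these classes, the expected number of elements of $H\cap K^x$ moving $s$ points is
$$\sum_C\frac{|C\cap H|\,|C\cap K|}{|C|}\le(81e^3)^ss^{-s/2}.\tag{6}$$
This bound is summable in $s$ and independent of $n$.

Now fix $s$. The wreath structure of $H$ gives fewer than $n$ blocks of size greater than one. Descending through this structure writes each element of $H$ as a product of disjoint *pieces*. Each piece lies in $H$, is supported on a block, and moves at least half of that block. There are $O_s(n)$ possible pieces moving at most $s$ points.

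An element that moves $s$ points and is not a product of disjoint transpositions of $H$ has at most $(s-1)/2$ pieces. So there are $O_s(n^{(s-1)/2})$ such elements. The same holds for $K$, and these elements contribute $O_s(n^{-1/2})$ to (6). By dominated convergence, with probability $1-o(1)$ the group $H\cap K^x$ is generated by its transpositions.

The transpositions of a soluble group are the edges of a disjoint union of cliques, each with at most four vertices. In particular $t_H,t_K\le3n/2$, so $\lambda\le9/2+o(1)$. Let $W$ be the number of edges common to the graphs of $H$ and $K^x$.

Consider the $j$th factorial moment of $W$. Ordered $j$-tuples of disjoint edges contribute
$$\big(t_H^j+O_j(n^{j-1})\big)\big(t_K^j+O_j(n^{j-1})\big)\frac{2^j(n-2j)!}{n!}=\lambda^j+O_j(1/n).$$
Any other configuration has $c$ components and $v\ge2c+1$ vertices, and contributes $O_j(n^{2c-v})=O_j(1/n)$. By the method of moments, applied along subsequences on which $\lambda$ converges, $\Pr(W=j)=e^{-\lambda}\lambda^j/j!+o(1)$ uniformly.

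The same estimate shows that the common edges are disjoint with probability $1-o(1)$. So $|H\cap K^x|=2^W$ with probability $1-o(1)$. Since $|HxK|=|H||K|/|H\cap xKx^{-1}|$, the limit law follows.

The lower bound for arbitrary soluble subgroups follows by embedding them in towers. It is sharp because $H=K=S_4\wr\dots\wr S_4$ has $3n/2$ transpositions. ∎
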